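# Breather walls and the failure of macroscopic fluctuation theory in anharmonic crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Hamiltonian dynamics of a crystal whose polynomial pinning potential has higher degree than its coupling potential, such as the $\phi^4$ lattice. The dimension, the temperature and the coupling strength are arbitrary. Macroscopic fluctuation theory predicts that suppressing the flow of heat for a diffusive time has a cost proportional to the volume. We show that this is false. Stopping the flow through a set of $m$ bonds up to time $t\ge m$ costs at most $m\,t^{o(1)}$, because a thin wall of nonresonant breathers is an almost perfect insulator.

We deduce that the probability of keeping a temperature profile for any polynomial time has the same exponential rate as the probability of seeing it once. We also construct initial states, within subextensive relative entropy of local equilibrium, which do not follow the heat equation.

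## 1 Introduction

Much of what is believed about heat transport at large scales can be condensed into one formula. Consider a system of linear size $N$ in dimension $d$ whose only conserved quantity is the energy, and observe it in equilibrium up to time $TN^2$. Macroscopic fluctuation theory [BDG+15] asserts that the rescaled energy density and current follow a prescribed history $(u,\mathbf j)$, with $\partial_tu+\operatorname{div}\mathbf j=0$, with a probability of order

$$\exp\Big(-N^d\Big[\mathcal S(u_0)+\int_0^T\!\!\int\frac{|\mathbf j-\chi\nabla\beta|^2}{4\chi}\,dr\,dt\Big]\Big).\tag{1.1}$$

Here $\mathcal S$ is the static rate function, $\beta$ is the inverse temperature at energy density $u$, and $\chi=\kappa/\beta^2$, where $\kappa>0$ is the thermal conductivity. The integral vanishes exactly when Fourier's law holds.

Formulas of this type have been proved for many stochastic lattice gases, beginning with [KOV89]. In [BDG+15, Section I] their structure is described as universal, and their derivation from Newton's equations is singled out as being beyond present methods. Two features of the stochastic theory will matter here:

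**a.** A violation of Fourier's law that lasts for a macroscopic time is exponentially unlikely in the volume.

**b.** The hydrodynamic equation holds for every initial law whose relative entropy with respect to a local Gibbs state is $o(N^d)$. This is the form of the hydrodynamic limit given by the relative entropy method [Yau91].

We show that both fail in the standard mechanical model of a heat conductor. On a finite graph with vertex set $\Lambda$, take the Hamiltonian

$$H=\sum_{x\in\Lambda}h_x,\qquad h_x=\frac{p_x^2}2+U(q_x)+\frac12\sum_{y\sim x}V(q_x-q_y).\tag{1.2}$$

Throughout, $U$ is a polynomial of degree $2k\ge4$ with leading coefficient $a>0$, and $V$ is an even polynomial of degree less than $2k$. The dynamics has no noise and no small parameter. The main example is the $\phi^4$ lattice, with $U$ quartic and $V$ quadratic. Simulations find that it conducts heat normally [AK00], although a proof remains a major challenge [BLR00].

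Little is known about (1.1) for deterministic systems. One of its consequences was found to agree with numerical computations for disordered harmonic crystals in [SD11]. A different functional was obtained in [LMZ10] for collisional models, in which particles can be arbitrarily slow. The authors did not expect that behaviour to occur in lattices with smooth interactions. Among stochastic models, pathological trajectories of finite cost were recently found for the Kipnis–Marchioro–Presutti process [Hey26].

Our mechanism involves *breathers*, that is, localized oscillations of high frequency [MA94, Bam96]. It is well known that they slow down relaxation [TA96, ICO+19]. For a single breather in a chain between heat baths, this was quantified in [HM09] using correctors that solve Poisson equations for the fast motion. We use such correctors to high order, for many breathers at once.

The closest rigorous results are those of [Huv13, DH15], where energy is shown to be localized to all orders in the coupling for disordered, rotor and discrete Schrödinger chains. See also [CM12] for adiabatic invariants at low temperature. These results concern typical equilibrium behaviour, on time scales that diverge only as a parameter of the model degenerates. Here all parameters are fixed and the time scale grows with the size of the system.

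Our basic result is Theorem 5.1. Divide the graph into cells, each at its own temperature, and let $\partial$ be the set of bonds between different cells. For every $\varepsilon>0$ and all large $t\ge|\partial|$, the probability that the cells are insulated from each other up to time $t$ is at least $\exp(-t^\varepsilon|\partial|)$. This bound does not depend on the volume.

On the torus, Theorem 6.4 then gives the exact asymptotics

$$\mathbf P\big(\text{the energy profile stays near }u\text{ up to time }N^A\big)\approx\exp\big(-N^d\mathcal S(u)\big)\tag{1.3}$$

for every $A>0$ and a dense class of temperature profiles. This contradicts (1.1), whatever the positive function $\kappa$ may be. Corollary 6.3 disproves (b). Finally, Theorem 5.3 shows that the effect can be made typical: a hot layer of bounded thickness insulates a chain with probability close to one.

We do not claim that Fourier's law fails for typical initial data drawn from a smooth local Gibbs state. That question remains open. Our results show that it cannot be settled by an argument that is insensitive to subextensive changes of entropy.

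Section 2 explains the mechanism informally. In Section 3 we construct quantities that are almost conserved in the presence of a wall of breathers, and in Section 4 we use them to bound the lifetime of the wall from below. Section 5 contains the results on insulation and Section 6 their macroscopic consequences.

## 2 A heuristic calculation

Nothing in this section is used in the proofs. An oscillator of amplitude $\lambda\gg1$ has energy of order $\lambda^{2k}$ and frequency of order $\lambda^{k-1}$. Its coupling to a neighbour is smaller than its energy by at least a factor $\lambda$. If its frequency is far from that of the neighbour, the force between them averages out, and only a correction of higher order remains.

Now put $n$ such oscillators in a row, with incommensurate frequencies. A process that carries energy from one side of the row to the other must involve all of them. It should therefore occur at a rate $\lambda^{C-cn}$. The Gibbs probability of the row is about $\exp(-Cn\lambda^{2k})$. If $\lambda$ is a small power of $t$ and $n$ is a large constant, we obtain a wall that lasts up to time $t$ and has probability at least $\exp(-t^\varepsilon)$.

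This reasoning requires the oscillators next to the wall to remain much slower than the wall itself. Conservation of energy does not ensure this, since the surrounding medium holds far more energy than the wall. Nor can we use the invariance of the Gibbs measure, since the two sides have different temperatures.

However, as long as the wall insulates, each side is in its own equilibrium. In equilibrium, fluctuations large enough to damage the wall are very rare. We will turn this circular argument into a proof by means of an almost invariant measure and a stopping time.

## 3 Approximate conservation laws

All graphs are finite and have degree at most $D$. Distances are graph distances. All inverse temperatures lie in a fixed interval $[\beta_-,\beta_+]\subset(0,\infty)$. For $B\subset\Lambda$, we write $H_B$ for the Hamiltonian of the subgraph induced by $B$. Set

$$e(p,q)=\tfrac12p^2+aq^{2k},\qquad e_x=e(p_x,q_x).$$

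By Young's inequality, for every $\delta>0$,

$$|U(q_x)-aq_x^{2k}|+|V(q_x-q_y)|\le\delta(e_x+e_y)+C_\delta.\tag{3.1}$$

In particular, $H$ has compact sublevel sets. Its flow $X_t$ is therefore global, and it preserves Lebesgue measure.

### 3.1 Walls

Let $(\Lambda_j)$ be a partition of $\Lambda$ into *cells*. Let $\partial$ be the set of bonds joining different cells, and let $\partial_j$ consist of those with an endpoint in $\Lambda_j$. We assume that $\partial\ne\emptyset$.

Given $n\ge1$, the *wall* $W$ is the set of sites within distance $n$ of an endpoint of a bond in $\partial$. We set $B=\Lambda\setminus W$ and $B_j=\Lambda_j\setminus W$, and we let $W^+$ be the set of sites within distance $n+2$ of $W$.

A path between two different sets $B_j$ crosses $\partial$, so its length exceeds $2n$. Also, every site of $\Lambda_j\cap W^+$ lies within distance $2n+2$ of an endpoint of a bond in $\partial_j$. Hence

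$$\text{a set of diameter at most }n\text{ meets at most one }B_j,\qquad|\Lambda_j\cap W^+|\le C|\partial_j|.\tag{3.2}$$

The oscillator with Hamiltonian $e$ has smooth action-angle variables $(I,\theta)\in(0,\infty)\times\mathbb R/2\pi\mathbb Z$ away from the origin. By homogeneity, $e=\mathcal E(I)$, where $\mathcal E(I)$ is a positive multiple of $I^{2k/(k+1)}$. The frequency $\mathcal E'$ is thus a diffeomorphism of $(0,\infty)$.

We call a family of actions $(I_x)_{x\in W}$ *admissible*, with constants $\gamma,\alpha>0$, if $\gamma\le I_x\le1/\gamma$ and the frequencies $\omega_x=\mathcal E'(I_x)$ satisfy

$$\Big|\sum_xm_x\omega_x\Big|\ge\gamma|m|^{-\alpha}\tag{3.3}$$

for every nonzero $m\in\mathbb Z^W$ whose support has diameter at most $n$. Here $|m|=\sum_x|m_x|$.

We fix such a family until the end of Section 4. The constants $c,C>0$ may depend on $U,V,D,\beta_\pm,n,\gamma,\alpha$. They never depend on the graph, on the partition, or on the parameter $\eta$ introduced next.

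### 3.2 Scalings

For small $\eta>0$, set

$$\lambda=\eta^{-(2k+1)},\qquad K=(\lambda\eta)^{2k},\qquad\sigma=\eta^{k-1},\qquad n_0=3k(2k+1).$$

The wall will have energy of order $\lambda^{2k}$ per site, and $K$ is the largest energy that we tolerate next to it. Note that

$$K=\eta^{-4k^2},\qquad\lambda^{2k-1}=K\eta,\qquad\sigma\le\eta,\qquad K\lambda^{k-1}\le\eta^{-n_0}.$$

For $x\in W$, define $(J_x,\theta_x)$ by requiring that $(\lambda^{-k}p_x,\lambda^{-1}q_x)$ have action $I_x+\eta^{k+1}J_x$ and angle $\theta_x$. For $y\in B$, write $q_y=\lambda\eta\,Q_y$ and $p_y=(\lambda\eta)^kP_y$. We work in the region

$$\mathcal W=\{|J_x|<1\text{ for all }x\in W\}.$$

At every site, $dp\,dq$ equals $(\lambda\eta)^{k+1}$ times the new area element. We write $\{\cdot,\cdot\}$ for the canonical bracket in the variables $(\theta,J)$ and $(Q,P)$.

Let $H_0=\sum_{x\in W}\omega_xJ_x$, and define $H_1$ by

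$$H=\lambda^{2k}\sum_{x\in W}\mathcal E(I_x)+K\big(\sigma^{-1}H_0+H_1\big).$$

The equations of motion then become

$$\dot f=\lambda^{k-1}\{f,H_0+\sigma H_1\}.\tag{3.4}$$

Finally, set $g_x=J_x^2$ for $x\in W$ and $g_y=e_y/K=e(P_y,Q_y)$ for $y\in B$. The *good set* is

$$G=\{g_x<1\text{ for all }x\in W^+\}.$$

It places no restriction on the sites outside $W^+$.

**Definition 3.1.** A *local sum of range $r$* is a decomposition $f=\sum_Sf_S$, indexed by sets $S\subset\Lambda$ of diameter at most $r$, with two properties:

- Each $f_S$ is a smooth function on $\mathcal W$ that depends only on the variables in $S$.
- Its derivatives of each order are bounded on $\{g_x<1,\ x\in S\}$, uniformly in $S$, $\eta$, the graph and the partition.

It is a *wall sum* if only sets that meet $W$ occur.

We assign the bracket $\{f_S,f'_{S'}\}$, which vanishes unless $S\cap S'\neq\emptyset$, to the set $S\cup S'$. The bracket of local sums of ranges $r$ and $r'$ is then a local sum of range $r+r'$. It is a wall sum if either factor is one.

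**Lemma 3.2.** *One has $H_1=H_B/K+\eta w$, where $H_B/K$ is a local sum and $w$ is a wall sum, both of range $1$.*

*Proof.* The terms of $H_B/K$ are polynomials in $(P,Q)$ with bounded coefficients, since $K=(\lambda\eta)^{2k}$ and $\lambda\eta\ge1$.

The remaining terms of $H_1$ are of two kinds. First, each $x\in W$ contributes

$$\eta^{-2k}\big(\mathcal E(I_x+\eta^{k+1}J_x)-\mathcal E(I_x)-\eta^{k+1}\omega_xJ_x\big),$$

which is $O(\eta^2)$ together with its derivatives. Second, there are the lower order terms of $U$ on $W$, and the bonds with an endpoint in $W$. These are polynomials of degree less than $2k$ in positions of size $O(\lambda)$, divided by $K$. They are $O(\lambda^{2k-1}/K)=O(\eta)$ together with their derivatives. ∎

### 3.3 Construction of the correctors

**Proposition 3.3.** *There are wall sums $\Psi_j$ and $\Psi_x$ of range $n+1$, whose terms respectively meet $B_j$ and contain $x\in W$, such that*

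$$\tilde E_j=H_{B_j}+K\eta\,\Psi_j,\qquad\tilde J_x=J_x+\eta\,\Psi_x$$

*satisfy, on $G$,*

$$\Big|\frac{d\tilde E_j}{dt}\Big|\le C\eta^{n+1-n_0}|\partial_j|,\qquad K\Big|\frac{d\tilde J_x}{dt}\Big|\le C\eta^{n+1-n_0}.\tag{3.5}$$

*Moreover, $|\Psi_j|\le C|\partial_j|$ and $|\Psi_x|\le C$ on $G$.*

*Proof.* We organize the correctors as a truncated Lie series, as in [DH15]. Until the last step, $\sigma$ is a formal variable, and $H_1$ is a coefficient that does not depend on it.

Write $\langle\cdot\rangle$ for the average over the angles. Let $f$ be a wall sum of range at most $n$. For each term, the Poisson equation

$$\{\Phi_S,H_0\}=\omega\cdot\partial_\theta\Phi_S=\langle f_S\rangle-f_S\tag{3.6}$$

can be solved by Fourier series in the angles of $S\cap W$. By (3.3), each derivative of $\Phi_S$ is controlled by finitely many derivatives of $f_S$. Hence $\Phi=\sum_S\Phi_S$ is a wall sum of the same range.

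We construct wall sums $\Phi_1,\dots,\Phi_n$, with $\Phi_i$ of range $i$. The maps $\mathcal T_i=\exp(\sigma^i\{\Phi_i,\cdot\})$ act on formal power series and preserve the bracket. We claim that the $\Phi_i$ can be chosen so that

$$\mathcal T_i\cdots\mathcal T_1(H_0+\sigma H_1)=H_0+\sigma H_B/K+\sum_{m\ge1}\sigma^mw_m^{(i)},\tag{3.7}$$

where $w_m^{(i)}$ is a wall sum of range $m$ whose terms do not depend on $\theta$ when $m\le i$.

For $i=0$ this is Lemma 3.2. Given (3.7) for $i-1$, let $\Phi_i$ solve (3.6) with $f=w_i^{(i-1)}$. Then $\mathcal T_i$ leaves the lower orders unchanged and replaces $w_i^{(i-1)}$ by its average. The new terms of order $\sigma^m$ are wall sums of range $m$, because both orders and ranges add under brackets. This proves the claim.

Write $\mathcal T=\mathcal T_n\cdots\mathcal T_1$ and $z_m=w_m^{(n)}$, so that $z_1=\eta\langle w\rangle$. Let $\mathcal N$ be the right-hand side of (3.7) for $i=n$, truncated after order $\sigma^n$. Define

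$$f_j=H_{B_j}/K+\sum_{m=1}^n\sigma^{m-1}\sum_{S\cap B_j\ne\emptyset}z_{m,S}.$$

By (3.2), $f_j$ depends only on $J$ and on the variables in $B_j$. Furthermore, $\mathcal N-\sigma\sum_jf_j$ depends only on $J$. None of these functions depends on $\theta$, so

$$\{f_j,\mathcal N\}=0,\qquad\{J_x,\mathcal N\}=0.$$

Let $f$ be one of the $f_j$ or one of the $J_x$, and let $\tilde f=\sum_{i=0}^n\sigma^if^{(i)}$ be the truncation of $\mathcal T^{-1}f$. Modulo $\sigma^{n+1}$, we have

$$\{\tilde f,H_0+\sigma H_1\}=\mathcal T^{-1}\{f,\mathcal N\}=0.$$

The left-hand side is a polynomial in $\sigma$ of degree at most $n+1$. We therefore obtain the exact identity

$$\{\tilde f,H_0+\sigma H_1\}=\sigma^{n+1}\{f^{(n)},H_1\}.\tag{3.8}$$

For $i\ge1$, the coefficient $f^{(i)}$ is a wall sum of range $i+1$. All of its terms meet $B_j$ if $f=f_j$, and all of them contain $x$ if $f=J_x$. The coefficient $f^{(0)}$ is either $J_x$, or $H_{B_j}/K$ plus $\eta$ times a wall sum whose terms meet $B_j$.

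Now substitute $\sigma=\eta^{k-1}\le\eta$, and set $\tilde E_j=K\tilde f_j$ and $\tilde J_x=\tilde f$ for $f=J_x$. These functions have the stated form.

A wall sum of range at most $n+2$ involves only sites of $W^+$, so its terms are bounded on $G$. At most $C$ of them contain a given site, and by (3.2) at most $C|\partial_j|$ of them meet $B_j$. This bounds $\Psi_j$, $\Psi_x$ and the bracket on the right of (3.8). The estimates (3.5) follow from (3.4), (3.8) and $K\lambda^{k-1}\le\eta^{-n_0}$. ∎

## 4 Lifetime of a wall

### 4.1 Bounds on Gibbs measures

The following estimate is a version of Dobrushin's classical argument [Dob70].

**Lemma 4.1.** *Let $b_x\in[\beta_-,\beta_+]$ and $b_{xy}\in[0,\beta_+]$. Let $\Xi$ be a measurable function that changes by at most $L$ when the variables at a single site are changed. The probability measure with density*

$$Z^{-1}\exp\Big(-\sum_xb_x\big(\tfrac12p_x^2+U(q_x)\big)-\sum_{\{x,y\}:\,x\sim y}b_{xy}V(q_x-q_y)-\Xi\Big)$$

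*satisfies $\mathbf E\exp(\beta_-e_x/2)\le C\exp(4L)$ for every $x$. If $\Xi=0$, the derivative of $\log Z$ with respect to any one of the coefficients is bounded by $C$.*

*Proof.* Let $M=\max_x\mathbf E\exp(\beta_-e_x/2)$. This is finite by (3.1), and $M\ge1$. Fix $\delta\le\beta_-/(8D)$. By (3.1), the conditional density at $x$, given all other sites, is proportional to $\exp(-b_xe_x+\rho)$, where

$$|\rho|\le\delta e_x+\delta\sum_{y\sim x}e_y+C+L.$$

Bounding the numerator and the normalization separately gives

$$\mathbf E\big(\exp(\beta_-e_x/2)\,\big|\,\text{other sites}\big)\le C\exp\Big(2L+2\delta\sum_{y\sim x}e_y\Big).$$

Hölder's inequality now yields $M\le C\exp(2L)M^{1/2}$, which is the first claim. Each derivative of $\log Z$ is minus the expectation of the corresponding term, so the second claim follows from (3.1). ∎

### 4.2 An almost invariant measure

Assign an inverse temperature $\beta_j$ to each cell. On $G$, define

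$$F=\sum_j\beta_j\tilde E_j+K\sum_{x\in W}\tilde J_x^2=\sum_j\beta_jH_{B_j}+K\sum_{x\in W}J_x^2+K\eta\,\Psi,\tag{4.1}$$

where

$$\Psi=\sum_j\beta_j\Psi_j+\sum_{x\in W}\big(2J_x\Psi_x+\eta\Psi_x^2\big).$$

This is a sum of terms of bounded range that involve only sites of $W^+$. We modify it outside $G$ by setting each term to zero whenever one of its sites has $g_x\ge1$. The right-hand side of (4.1) then defines $F$ on all of $\mathcal W$. We have $|\Psi|\le C|\partial|$ everywhere, and $\Psi$ changes by at most $C$ when a single site is changed. Set

$$d\nu=Z_\nu^{-1}\,\mathbf 1_{\mathcal W}\exp(-F)\,dp\,dq,\qquad\tau(z)=\inf\{s\ge0:X_sz\notin G\}.$$

Building a measure from a modified energy is a device familiar from the study of quasi-invariance for Hamiltonian PDEs [Tzv15].

**Proposition 4.2.** *Let $\eta$ be small enough, and let $t\ge1$ satisfy $t|\partial|\le\eta^{n_0-n}$. Then*

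$$\nu(\tau\le t)\le\exp(-cK).$$

*On $\{\tau>t\}$, one has $|H_{B_j}(s)-H_{B_j}(0)|\le CK\eta|\partial_j|$ for all $j$ and all $s\in[0,t]$.*

*Proof.* The second assertion is immediate from Proposition 3.3. For the first, we begin with some static bounds.

Conditionally on the wall variables, $\nu$ is a measure on the sites of $B$ to which Lemma 4.1 applies with $L=CK\eta$. Therefore

$$\int\exp(\beta_-e_y/2)\,d\nu\le\exp(CK\eta),\qquad y\in B.\tag{4.2}$$

For $x\in W$, the conditional density of $J_x$ on $(-1,1)$, given all other variables, is proportional to $\exp(-KJ_x^2+O(K\eta))$. Comparing the sets $\{J_x^2>1/2\}$ and $\{J_x^2\le1/4\}$ gives

$$\nu(J_x^2>1/2)\le2\exp(-K/4+CK\eta).$$

Combining this with (4.2) and Chebyshev's inequality, we find for small $\eta$ that

$$\nu(g_x>1/2)\le\exp(-cK),\qquad x\in W^+.\tag{4.3}$$

On $G$, the equations of motion give, for $x\in W^+$,

$$|\dot g_x|\le\eta^{-C}\Big(1+\sum_{y\sim x,\ y\in B}e_y\Big).$$

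By (4.2), the right-hand side has norm at most $\eta^{-C}$ in $L^2(\nu)$, with a larger $C$. The Cauchy–Schwarz inequality and (4.3) show that the function $\varphi_x=\mathbf 1_G\mathbf 1_{\{g_x>1/2\}}|\dot g_x|$ satisfies

$$\int\varphi_x\,d\nu\le\eta^{-C}\exp(-cK/2).\tag{4.4}$$

We now transport this bound along the flow. If $s\le t$ and $\tau(z)>s$, then (3.5) gives

$$|F(X_sz)-F(z)|\le Ct|\partial|\,\eta^{n+1-n_0}\le C\eta\le1.$$

Since $X_s$ preserves Lebesgue measure, it follows that

$$\int_{\{\tau>s\}}\varphi_x(X_sz)\,\nu(dz)\le3\int\varphi_x\,d\nu.\tag{4.5}$$

Suppose that initially $g_x\le1/2$ for all $x\in W^+$, and that $\tau\le t$. Then one of the $g_x$ reaches $1$ at time $\tau$, and so

$$\sum_{x\in W^+}\int_0^t\mathbf 1_{\{\tau>s\}}\,\varphi_x(X_sz)\,ds\ge\frac12.$$

Markov's inequality and (4.3)–(4.5) yield

$$\nu(\tau\le t)\le|W^+|\exp(-cK)+6t\,|W^+|\,\eta^{-C}\exp(-cK/2).$$

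Finally, $t|W^+|\le C\eta^{-n}$ and $K=\eta^{-4k^2}$. The prefactors can therefore be absorbed by decreasing $c$. ∎

## 5 Lack of heat flow

### 5.1 The cost of insulation

Let $E_j=\sum_{x\in\Lambda_j}h_x$ be the energy of the $j$th cell. Let $\mu$ be the local Gibbs measure with density $Z_\mu^{-1}\exp(-\sum_j\beta_jE_j)$.

**Theorem 5.1.** *For every $\varepsilon>0$ there is $t_0$, depending only on $\varepsilon,U,V,D,\beta_\pm$, such that for every graph, every partition and every $t\ge\max\{t_0,|\partial|\}$,*

$$\mu\Big(\sup_{0\le s\le t}|E_j(s)-E_j(0)|\le t^\varepsilon|\partial_j|\ \text{ for all }j\Big)\ge\exp\big(-t^\varepsilon|\partial|\big).$$

*Proof.* Choose $\eta$ so that $\lambda^{2k}=t^{\varepsilon/2}$, and fix an integer $n\ge n_0+8k(2k+1)/\varepsilon$. Then $t|\partial|\le t^2\le\eta^{n_0-n}$.

We first need admissible actions whose constants do not depend on the graph. A ball of radius $n$ contains at most $M=(D+1)^n$ sites. A greedy colouring with $M$ colours therefore gives different colours to any two distinct sites within distance $n$. Fix a Diophantine vector in $(0,\infty)^M$, and give each wall site the frequency indexed by its colour. The corresponding actions are admissible, with constants depending only on $U$ and $M$.

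Proposition 4.2 now applies, and $\nu(\tau>t)\ge1/2$ for large $t$.

The difference $E_j-H_{B_j}$ consists of at most $C|\partial_j|$ terms that involve only sites of $W^+$. Each of them is $O(\lambda^{2k})$ on $G$. Consequently, on $\{\tau>t\}$ and for $s\le t$,

$$|E_j(s)-E_j(0)|\le C\lambda^{2k}|\partial_j|\le t^\varepsilon|\partial_j|.$$

For the same reason, $|F-\sum_j\beta_jE_j|\le C\lambda^{2k}|\partial|$ on $G$. Hence

$$\mu(\tau>t)\ge\frac{Z_\nu}{2Z_\mu}\exp\big(-C\lambda^{2k}|\partial|\big).\tag{5.1}$$

It remains to compare the two normalizations. Let $Z_B$ be the integral of $\exp(-\sum_j\beta_jH_{B_j})$ over the variables in $B$. At each wall site, the annulus $\{|J_x|<1\}$ has area $4\pi(\lambda\eta)^{k+1}\ge1$. By (4.1),

$$Z_\nu\ge\exp(-CK|\partial|)\,Z_B.$$

By Lemma 4.1, removing the bonds that touch $W$ changes $\log Z_\mu$ by at most $C|\partial|$. Each of the resulting isolated sites contributes a bounded factor, so $Z_\mu\le\exp(C|\partial|)\,Z_B$.

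Inserting these bounds into (5.1) gives $\mu(\tau>t)\ge\exp(-Ct^{\varepsilon/2}|\partial|)$, which proves the theorem. ∎

**Remark 5.2.** Take a chain whose two halves start at different temperatures. For a long diffusive chain, macroscopic fluctuation theory predicts that the heat $Q_t$ crossing the origin obeys a large deviation principle with speed $\sqrt t$, with a positive cost for $Q_t=o(\sqrt t)$ [DG09]. Theorem 5.1 gives $\mu(|Q_t|\le t^\varepsilon)\ge\exp(-t^\varepsilon)$, uniformly in the length of the chain.

### 5.2 Hot layers

When the number of bonds in $\partial$ is bounded, the wall need not be tuned. It is enough to heat it. Let $\mu_\Theta$ be the probability measure with density proportional to

$$\exp\Big(-\sum_j\beta_jH_{B_j}-H_W/\Theta\Big).$$

Thus the sets $B_j$ and $W$ are prepared in equilibrium separately, and are joined at time zero.

**Theorem 5.3.** *For every $A>0$ and $R\ge1$ there is a wall width $n$ such that*

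$$\lim_{\Theta\to\infty}\mu_\Theta\Big(\sup_{0\le s\le\Theta^A}|H_{B_j}(s)-H_{B_j}(0)|\le\Theta\ \text{ for all }j\Big)=1,$$

*uniformly over all graphs, all partitions with $|\partial|\le R$, and all $\beta_j\in[\beta_-,\beta_+]$.*

*Proof.* Choose $\eta$ so that $\lambda^{2k}=\Theta$, and fix $n>n_0+2k(2k+1)A$. Then $t=\Theta^A$ satisfies the hypothesis of Proposition 4.2 for large $\Theta$.

The size of $W$ is at most some $M=M(n,R,D)$, so only finitely many induced graphs occur on $W$. By (3.1) and dominated convergence, the law of $(\lambda^{-k}p_x,\lambda^{-1}q_x)_{x\in W}$ converges in total variation to the measure $\varrho$ with density proportional to $\exp(-\sum_{x\in W}\mathcal E(I_x))$. We may therefore replace $\mu_\Theta$ by $\mu_B\otimes\varrho$, where $\mu_B$ is its marginal on $B$.

Let $\mathcal D_\gamma$ be the set of action vectors in $[\gamma,1/\gamma]^W$ that satisfy (3.3), with $\alpha=M$, for all nonzero $m\in\mathbb Z^W$. Almost every frequency vector is Diophantine with this exponent, and $\mathcal E'$ is a diffeomorphism. Hence $\varrho(\mathcal D_\gamma)\to1$ as $\gamma\to0$.

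Fix $\gamma$. Cover $\mathcal D_\gamma$ by at most $\eta^{-C}$ cubes of half-side $\eta^{k+2}$ with centres in $\mathcal D_\gamma$. Each centre is admissible, and so defines variables $J$, a measure $\nu$ and an exit time $\tau$. In these variables, its cube is $\{|J_x|\le\eta\text{ for all }x\in W\}$.

On this cube, we compare densities with respect to $\mu_B\otimes dJ\,d\theta$. The density of $\mu_B\otimes\varrho$ is at most $C$. By (4.1) and $|\partial|\le R$, the density of $\nu$ is at least $\exp(-CK\eta)$. Proposition 4.2 then bounds the probability of starting in the cube and having $\tau\le t$ by $C\exp(CK\eta-cK)$. The sum of these bounds over all cubes tends to zero.

On $\{\tau>t\}$, each $H_{B_j}$ changes by at most $CK\eta R=o(\Theta)$. It remains to let $\gamma\to0$. ∎

**Remark 5.4.** Take a ring of $N$ oscillators made of two arcs at different temperatures. Heat a bounded number of sites at each junction to temperature $N^\varepsilon$, with $\varepsilon<1$. With probability tending to one, the energy of each arc changes by $o(N)$ up to time $N^3$, far beyond the diffusive time.

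## 6 Failure of the fluctuation formula

### 6.1 Local equilibrium

From now on, $\Lambda=(\mathbb Z/N\mathbb Z)^d$. For a positive Lipschitz function $\beta$ on the unit torus, define

$$d\mu_N^\beta=\frac1{Z_N(\beta)}\exp\Big(-\sum_x\beta(x/N)h_x\Big)dp\,dq,\qquad\pi_t=\frac1{N^d}\sum_xh_x(t)\,\delta_{x/N}.$$

We measure energy profiles in the norm

$$\|\pi\|=\sup\{|\pi(\varphi)|:\ |\varphi|\le1,\ \operatorname{Lip}\varphi\le1\}.$$

For any local Gibbs measure with inverse temperatures in $[\beta_-,\beta_+]$, Lemma 4.1 (with $\beta_-/2$ in place of $\beta_-$) gives $\mathbf E\exp(\beta_-H/2)\le\exp(CN^d)$. Hence, for a suitable constant $C_1$,

$$\mathbf P(H>C_1N^d)\le\exp(-N^d).\tag{6.1}$$

On $\{H\le C_1N^d\}$, conservation of energy and (3.1) give

$$\sum_x|h_x(t)|\le CN^d\quad\text{for all }t.\tag{6.2}$$

The next lemma is standard. We include the short proof.

**Lemma 6.1.** *There is a strictly convex function $\psi$ on $(0,\infty)$ such that $N^{-d}\log Z_N(\beta)\to\int\psi(\beta(r))\,dr$ for every positive Lipschitz $\beta$.*

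*Call $\beta$ regular if $\psi$ is differentiable at $\beta(r)$ for almost every $r$, and in that case set $u=-\psi'\circ\beta$. Then, for every $\delta>0$, there is $c>0$ such that $\mu_N^\beta(\|\pi_0-u\|>\delta)\le\exp(-cN^d)$ for large $N$.*

*Proof.* Let $\ell^d\psi_\ell(b)$ be the logarithm of the partition function of a cube of side $\ell$, with free boundary conditions, at inverse temperature $b$. Place $\lfloor N/\ell\rfloor^d$ disjoint such cubes in $\Lambda$. Remove every bond that is not inside a cube, and make $\beta$ constant on each cube. Lemma 4.1 gives

$$\limsup_{N\to\infty}\Big|N^{-d}\log Z_N(\beta)-\int\psi_\ell(\beta(r))\,dr\Big|\le C/\ell.$$

For constant $\beta$, this shows that the limit $\psi$ exists and that $\psi_\ell\to\psi$ locally uniformly. The general case follows. Integrating out the momenta shows that $\psi(b)+\frac12\log b$ is convex, so $\psi$ is strictly convex.

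Let $\beta$ be regular and $\varphi$ Lipschitz. For small $s$,

$$\lim_{N\to\infty}N^{-d}\log\int\exp\big(sN^d\pi_0(\varphi)\big)\,d\mu_N^\beta=\int\big(\psi(\beta-s\varphi)-\psi(\beta)\big)\,dr=s\int u\varphi\,dr+o(s).$$

By Chebyshev's inequality, $\pi_0(\varphi)$ concentrates at $\int u\varphi\,dr$ exponentially in $N^d$. The test functions in the definition of $\|\cdot\|$ form a compact set for the uniform norm. By (6.1) and (6.2), it therefore suffices to consider finitely many of them. ∎

A convex function is differentiable outside a countable set. Every nonconstant real analytic $\beta>0$ is therefore regular, whether or not the crystal has phase transitions.

### 6.2 Frozen profiles

**Theorem 6.2.** *Let $\beta$ be positive and Lipschitz, let $A>0$ and let $\varepsilon\in(0,1/2)$. For large $N$, the event*

$$\mathcal F_N=\Big\{\sup_{0\le t\le N^A}\|\pi_t-\pi_0\|\le N^{-1/2+\varepsilon}\Big\}$$

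*satisfies $\mu_N^\beta(\mathcal F_N)\ge\exp(-N^{d-1/2+\varepsilon})$.*

*Proof.* We may assume that $A\ge d+1$. Partition $\Lambda$ into boxes with sides between $\sqrt N$ and $2\sqrt N$, so that $|\partial|\le CN^{d-1/2}$. Let $\beta_j$ be a value taken by $\beta$ on the $j$th box, and let $\mu$ be the corresponding measure from Section 5.1.

Apply Theorem 5.1 with $t=N^A$ and exponent $\varepsilon/(2A)$, and intersect the resulting event with $\{H\le C_1N^d\}$. By (6.1), we obtain an event $\mathcal A$ such that

$$\mu(\mathcal A)\ge\exp\big(-CN^{d-1/2+\varepsilon/2}\big).$$

A test function varies by at most $CN^{-1/2}$ on each box. By (6.2), on $\mathcal A$ and for $t\le N^A$,

$$\|\pi_t-\pi_0\|\le N^{-d}\sum_j|E_j(t)-E_j(0)|+CN^{-1/2}\le CN^{-1/2+\varepsilon/2}.$$

Thus $\mathcal A\subset\mathcal F_N$ for large $N$.

The inverse temperatures defining $\mu$ and $\mu_N^\beta$ differ by at most $CN^{-1/2}$ at each site. Lemma 4.1 and (6.2) then give $d\mu_N^\beta/d\mu\ge\exp(-CN^{d-1/2})$ on $\mathcal A$, and the claim follows. ∎

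**Corollary 6.3.** *Let $\beta$ be regular, and let $A$ and $\varepsilon$ be as above. There are initial laws whose relative entropy with respect to $\mu_N^\beta$ is at most $N^{d-1/2+\varepsilon}$, and under which $\sup_{t\le N^A}\|\pi_t-u\|\to0$ in probability.*

*Proof.* Condition $\mu_N^\beta$ on $\mathcal F_N$. The relative entropy is $-\log\mu_N^\beta(\mathcal F_N)$. By Lemma 6.1 and Theorem 6.2, the event $\{\|\pi_0-u\|>\delta\}$ has vanishing conditional probability for every $\delta>0$. ∎

A time-independent solution of the heat equation on the torus satisfies $\operatorname{div}(\chi\nabla\beta)=0$. Testing against $\beta$ shows that $\beta$ is constant if $\chi>0$. For nonconstant $\beta$, the states of Corollary 6.3 therefore do not follow the heat equation, and property (b) of the introduction is false.

We can now prove (1.3). Fix an equilibrium inverse temperature $\beta_0>0$. For regular $\beta$ and $u=-\psi'\circ\beta$, set

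$$\mathcal S(u)=\int\Big(\psi(\beta_0)-\psi(\beta(r))+(\beta_0-\beta(r))\,u(r)\Big)\,dr.$$

**Theorem 6.4.** *For every regular $\beta$ and every $A>0$,*

$$\lim_{\delta\to0}\limsup_{N\to\infty}\Big|\,N^{-d}\log\mu_N^{\beta_0}\Big(\sup_{0\le t\le N^A}\|\pi_t-u\|\le\delta\Big)+\mathcal S(u)\Big|=0.$$

*The same holds if the constraint is imposed only at $t=0$.*

*Proof.* Both events are contained in $\{\|\pi_0-u\|\le\delta\}$. On this set, Lemma 6.1 gives

$$N^{-d}\log\frac{d\mu_N^{\beta_0}}{d\mu_N^\beta}=\pi_0(\beta-\beta_0)+N^{-d}\log\frac{Z_N(\beta)}{Z_N(\beta_0)}=-\mathcal S(u)+O(\delta)+o(1).$$

For large $N$, both events contain $\mathcal F_N\cap\{\|\pi_0-u\|\le\delta/2\}$. By Theorem 6.2 and Lemma 6.1, their probabilities under $\mu_N^\beta$ lie between $\exp(-o(N^d))$ and $1$. Combining these two facts proves the theorem. ∎

To compare this with (1.1), note that a history with time-independent $u$ has $\operatorname{div}\mathbf j=0$, so that $\int\mathbf j\cdot\nabla\beta\,dr=0$. The best choice of current is then $\mathbf j=0$, and (1.1) predicts the rate

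$$\mathcal S(u)+\frac T4\int\chi\,|\nabla\beta|^2\,dr.$$

This is strictly larger than $\mathcal S(u)$ whenever $\chi>0$ and $\beta$ is not constant. By Theorem 6.4, the true rate is $\mathcal S(u)$ for every $T$. The formula (1.1) therefore fails for all the crystals (1.2), in every dimension and at every temperature.

**Remark 6.5.** The proof uses the unboundedness of the local energy and the dominance of the pinning at high energies. It says nothing about bounded spins, or about models in which the coupling grows at least as fast as the pinning.

## References

[AK00] K. Aoki and D. Kusnezov. Bulk properties of anharmonic chains in strong thermal gradients: non-equilibrium $\phi^4$ theory. *Phys. Lett. A* 265 (2000), 250–256.

[Bam96] D. Bambusi. Exponential stability of breathers in Hamiltonian networks of weakly coupled oscillators. *Nonlinearity* 9 (1996), 433–457.

[BDG+15] L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim. Macroscopic fluctuation theory. *Rev. Mod. Phys.* 87 (2015), 593–636.

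[BLR00] F. Bonetto, J. L. Lebowitz and L. Rey-Bellet. Fourier's law: a challenge to theorists. In *Mathematical Physics 2000*, Imperial College Press, 2000, 128–150.

[CM12] A. Carati and A. M. Maiocchi. Exponentially long stability times for a nonlinear lattice in the thermodynamic limit. *Comm. Math. Phys.* 314 (2012), 129–161.

[DG09] B. Derrida and A. Gerschenfeld. Current fluctuations in one dimensional diffusive systems with a step initial density profile. *J. Stat. Phys.* 137 (2009), 978–1000.

[DH15] W. De Roeck and F. Huveneers. Asymptotic localization of energy in nondisordered oscillator chains. *Comm. Pure Appl. Math.* 68 (2015), 1532–1568.

[Dob70] R. L. Dobrushin. Prescribing a system of random variables by conditional distributions. *Theory Probab. Appl.* 15 (1970), 458–486.

[Hey26] D. Heydecker. Pathological large deviations of the KMP process in dimension $d\ge2$. arXiv:2605.26652 (2026).

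[HM09] M. Hairer and J. C. Mattingly. Slow energy dissipation in anharmonic oscillator chains. *Comm. Pure Appl. Math.* 62 (2009), 999–1032.

[Huv13] F. Huveneers. Drastic fall-off of the thermal conductivity for disordered lattices in the limit of weak anharmonic interactions. *Nonlinearity* 26 (2013), 837–854.

[ICO+19] S. Iubini, L. Chirondojan, G.-L. Oppo, A. Politi and P. Politi. Dynamical freezing of relaxation to equilibrium. *Phys. Rev. Lett.* 122 (2019), 084102.

[KOV89] C. Kipnis, S. Olla and S. R. S. Varadhan. Hydrodynamics and large deviation for simple exclusion processes. *Comm. Pure Appl. Math.* 42 (1989), 115–137.

[LMZ10] R. Lefevere, M. Mariani and L. Zambotti. Macroscopic fluctuations theory of aerogel dynamics. arXiv:1007.3080 (2010).

[MA94] R. S. MacKay and S. Aubry. Proof of existence of breathers for time-reversible or Hamiltonian networks of weakly coupled oscillators. *Nonlinearity* 7 (1994), 1623–1643.

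[SD11] K. Saito and A. Dhar. Additivity principle in high-dimensional deterministic systems. *Phys. Rev. Lett.* 107 (2011), 250601.

[TA96] G. P. Tsironis and S. Aubry. Slow relaxation phenomena induced by breathers in nonlinear lattices. *Phys. Rev. Lett.* 77 (1996), 5225–5228.

[Tzv15] N. Tzvetkov. Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations. *Forum Math. Sigma* 3 (2015), e28.

[Yau91] H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg–Landau models. *Lett. Math. Phys.* 22 (1991), 63–80.
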